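\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Ka}{{\mathcal K}}
\newcommand{\Pa}{{\mathcal P}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\eps}{\varepsilon}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Near--Ground States of Quantum Spin Glasses in One Round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Gaussian $k$--local Hamiltonian on $n$ qubits we give an efficient
quantum circuit whose output has, on average, a fraction
$1-O(1/k+k/\sqrt n)$ of the optimal energy. The circuit evolves halves of $n$
Bell pairs with the Hamiltonian and then applies one fixed gate to each pair.
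The same ratio is obtained for the Sachdev--Ye--Kitaev model and for sparse
versions of both models. The proof of optimality settles the conjecture of
Basso, Chen and Dalzell that the norm of the spin Hamiltonian is of order
$\sqrt n/k$ in the whole range $k=O(\sqrt n)$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Random local Hamiltonians}
The quantum $k$--spin glass is the random matrix
\begin{equation}\label{eq:X}
X=\frac{1}{\sqrt m}\sum_{j=1}^m g_jP_j ,
\end{equation}
where the $g_j$ are independent standard Gaussian variables and
$P_1,\dots,P_m$ are all tensor products of Pauli matrices which act
nontrivially on exactly $k$ out of $n$ qubits. With products of $k$ Majorana
operators in place of the $P_j$ one obtains the Sachdev--Ye--Kitaev (SYK) model.
Since $X$ and $-X$ have the same law, the search for a ground state is
equivalent to the search for a state with energy close to the largest
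eigenvalue $\lmax(X)$. We ask what fraction of $\lmax(X)$ an efficient quantum
algorithm can reach.

\subsubsection{Algorithms}
Hastings and O'Donnell \cite{HO} reached a constant fraction for the SYK model
with $k=4$. The extension of their method in \cite{HSHT} loses a factor
exponential in $k$. Basso, Chen and Dalzell \cite{BCD} found a dissipative
algorithm which reaches energy $\Omega(\sqrt n/k)$ in both models.

A ratio close to one was obtained by Chen, Dalzell, Berta, Brand\~ao and Tropp
\cite{CDBBT} for completely nonlocal Pauli sums. There a positive proportion of
the eigenvalues lies near the edge, and phase estimation finds them. This
strategy breaks down for $k\ll\sqrt n$, where such eigenvalues are rare.
It was left open in \cite{BCD} whether a ratio $1-o(1)$ can be reached for
local spin models, with the comment that their glassy behaviour might make
this hard even for a quantum computer. For the SYK model an adiabatic cooling
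protocol was studied, numerically and by physical arguments, in \cite{SKSMY}.

\subsubsection{The optimal energy}
To measure an algorithm one has to know $\lmax(X)$. For the SYK model Basu,
Kothari and Midha \cite{BKM} proved that it is $(1+o(1))\sqrt{2n}/k$ when
$1\ll k\ll\sqrt n$, and He \cite{He} determined it for the other values of
$k$. Thus the algorithm of \cite{BCD} is optimal up to a constant factor in
that model.

For spins it was conjectured in \cite{BCD} that $\E\|X\|$ is again of order
$\sqrt n/k$ for $k=O(\sqrt n)$. The best upper bound in the literature that we
are aware of is $O(\sqrt{n/k})$, from \cite{BKM}, where the conjecture is left
open. It certifies an approximation ratio $\Omega(1/\sqrt k)$.

\subsubsection{Results}
We show that the ratio
\[
1-O\Big(\frac1k+\frac{k}{\sqrt n}\Big)
\]
is reached, for spins as well as for fermions, by one evolution with $X$
followed by one layer of gates which do not depend on $X$
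(Theorem~\ref{th:main}). The ratio tends to one throughout the range
$1\ll k\ll\sqrt n$. The same is true for sparse models with polynomially many
terms, where the circuit has size polynomial in $n$ for all such $k$.
We also prove the conjecture of \cite{BCD} (Theorem~\ref{th:norm}). The two
theorems give $\E\|X\|=(1+o(1))\sqrt{3n}/k$ for spins when $1\ll k\ll\sqrt n$.
For a fixed $k$ we make no claim about the last fraction $O(1/k)$ of the energy.

\subsection{Overlaps and deformed Gaussian variables}
Our starting point is the random matrix model of \'Sniady \cite{Sn}, itself
motivated by Speicher's central limit theorem \cite{Sp}. \'Sniady adds Gaussian
matrices which act on different subsets of the factors of a tensor product.
The cost of exchanging two summands is a product over the sites which they
share. The sum therefore behaves like $a+a^*$, where
\begin{equation}\label{eq:q}
aa^*-qa^*a=1
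\end{equation}
is the relation studied in \cite{BS}, and $q$ is a value of the generating
function of the overlap of two random subsets. The same mechanism gives the
density of states of (\ref{eq:X}) for $k\asymp\sqrt n$, see \cite{ES,BINT}.

In \cite{Sn} the mechanism is applied to moments of a fixed order, which do not
see the edge of the spectrum when $k\ll\sqrt n$. We turn the law of the overlap
into two inequalities which remain useful at the edge. One is a differential
inequality for the evolution $e^{itX}$. The other is an operator inequality
which replaces (\ref{eq:q}).

Some further ingredients are borrowed. The decomposition of the $g_j$ into
creation and annihilation operators is used to estimate norms in
\cite{BKM,He,BKNPW}. The growth of the weight of an operator in the SYK model
was computed in \cite{RSS}. Its relation to the number of quanta of the
oscillator (\ref{eq:q}), and to Liouville's equation, is explained in
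\cite{Li}. The gate which rotates a phase in proportion to this weight appears
in teleportation protocols \cite{Br}.

\subsection{Overview of the paper}
Sect.~\ref{sec:heur} explains informally why the circuit works.
In Sect.~\ref{sec:model} we define the Hamiltonians and the circuit.
In Sect.~\ref{sec:main} we state the main theorem and estimate the energy of
the output from below. In Sect.~\ref{sec:norm} we estimate the largest
eigenvalue from above, which completes the proof. The auxiliary statements are
proved in Sect.~\ref{sec:tech}.

\section{Heuristics of the Deformed Oscillator}\label{sec:heur}
Nothing in this section is used in the proofs.

Two Pauli strings of weight $k$ share on average $k^2/n$ sites, and each shared
site contributes a mean exchange sign $-\frac13$. This suggests
(\ref{eq:q}) with $q\approx e^{-\lambda}$, where $\lambda=\frac{4k^2}{3n}$ is
small. If $N$ counts the quanta of the oscillator, then
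$a^*a=(1-q^N)/(1-q)$. For small $\lambda$ the variable $y=\lambda N$ and the
phase $p$ of $a$ are nearly classical, and
\[
X\approx\frac{2}{\sqrt\lambda}\sqrt{1-e^{-y}}\,\cos p .
\]
A nearly optimal state needs a large $y$ and $p=0$.

Start from the vacuum and evolve with $X$. The energy stays zero, so $p=\pi/2$,
while $y=2\log\cosh(\sqrt\lambda\,t)$ grows. After a while the amplitude is
almost maximal and only the phase is wrong. The operator $e^{-i\pi N/2}$ would
correct it.

Unfortunately $N$ acts on the Gaussian variables and not on the qubits. However,
overlaps are small compared with $k$, so each new quantum raises the weight of
a Pauli string by almost exactly $k$. We can thus replace $N$ by the weight
divided by $k$, and the weight is a sum of terms acting on single sites.

\section{The Hamiltonians and the Circuit}\label{sec:model}
\subsection{Notations}
The letter $C$ denotes absolute constants which may change from line to line.
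We write $\Tr$ for the trace, $\tr$ for the normalised trace, and
$x_+=\max(x,0)$. Scalar products are linear in the second variable.

\subsection{Strings}
We treat two cases together.
\begin{itemize}
\item \emph{Spins.} Here $\Aa=M_2(\C)^{\otimes n}$ and $\kappa=\frac43$.
A string is a tensor product $B=B_1\otimes\dots\otimes B_n$ of identities and
Pauli matrices. Its support is $\{i:B_i\ne1\}$.
\item \emph{Fermions.} Here $n$ and $k$ are even, $\kappa=2$, and
$\Aa=M_{2^{n/2}}(\C)$ is generated by anticommuting hermitian unitaries
$\psi_1,\dots,\psi_n$. The string with support $\{i_1<\dots<i_b\}$ is
$i^{b(b-1)/2}\psi_{i_1}\cdots\psi_{i_b}$.
\end{itemize}
Strings are hermitian unitaries, and they form an orthonormal basis of $\Aa$
for the scalar product $\tr A^*B$. The weight $|B|$ is the size of the support,
and $\Pa_s$ is the set of strings of weight $s$. A product $PB$ of strings is a
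multiple of a string, whose weight we denote by $|PB|$.

The sign $\eps(P,B)$ is defined by $PB=\eps(P,B)BP$. The overlap $o(P,B)$ is the
number of sites common to the two supports. For $P\in\Pa_k$ we have
\begin{equation}\label{eq:weight}
0\le k+|B|-|PB|\le 2\,o(P,B).
\end{equation}
If $P$ is uniformly distributed on $\Pa_k$, then
\begin{equation}\label{eq:overlap}
\E\,\eps(P,B)=\E\,(1-\kappa)^{o(P,B)}.
\end{equation}
Indeed, for fermions $\eps(P,B)=(-1)^{o(P,B)}$. For spins, given the support of
$P$, the common sites contribute independent signs of mean $-\frac13$.

\subsection{Dense and sparse models}
Let $X$ be given by (\ref{eq:X}). In the \emph{dense} model $P_1,\dots,P_m$ is
a list of all elements of $\Pa_k$. In the \emph{sparse} model the $P_j$ are
uniformly distributed on $\Pa_k$, independent of each other and of the $g_j$.
We put
\[
\lambda=\frac{\kappa k^2}{n},\qquad E_*=\frac{2}{\sqrt\lambda},
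\]
so that $E_*=\sqrt{3n}/k$ for spins and $E_*=\sqrt{2n}/k$ for fermions. The
small parameter is
\begin{equation}\label{eq:eta}
\eta=\frac1k+\frac{k}{\sqrt n}\quad\text{(dense)},\qquad
\eta=\frac1k+\frac{k}{\sqrt n}+k\Big(\frac nm\Big)^{1/4}\quad\text{(sparse)}.
\end{equation}

\subsection{The circuit}
Let $S:\Aa\to\Aa$ be the linear map with $S(B)=|B|\,B$ for every string $B$.

\begin{definition}\label{def:circuit}
For $0<\eta<1$ let
\[
\tau=\log\frac1\eta,\qquad T=\frac{\tau}{\sqrt\lambda},\qquad
\theta=\frac{\pi}{2k}.
\]
Let $V=e^{-i\theta S}\big(e^{iTX}\big)\in\Aa$. The output state is the state
$A\mapsto\tr V^*AV$ on $\Aa$, and its energy is $\En=\tr V^*XV$.
\end{definition}

The map $e^{-i\theta S}$ is unitary, so $\tr V^*V=1$ and $\En\le\lmax(X)$.

For spins the state is prepared as follows. Let
$\beta=(|00\rangle+|11\rangle)/\sqrt2$. The map
$A\mapsto(A\otimes1)\beta^{\otimes n}$ identifies $\Aa$ with the space of $n$
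pairs of qubits. It turns $S$ into $\sum_i(1-\Pi_i)$, where $\Pi_i$ projects
the $i$-th pair onto $\beta$. Thus we prepare $n$ Bell pairs, apply $e^{iTX}$
to the first qubits, apply $e^{-i\theta(1-\Pi_i)}$ to each pair, and discard
the second qubits. This is one round of the quantum approximate optimisation
algorithm \cite{FGG}, with $S$ as the mixing Hamiltonian.

For fermions we identify the ordered monomials in the $\psi_i$ with the
computational basis of $n$ qubits. Left multiplication by $\psi_i$ becomes a
Jordan--Wigner operator, the identity becomes $|0\cdots0\rangle$, and
$e^{-i\theta S}$ is a product of one--qubit phase gates.

We have $T\le\sqrt n\log k$, and $\sum_j|g_j|\le2m$ except with probability
exponentially small in $m$. A product formula \cite{Ll} then implements the
circuit to accuracy $\delta$ with a number of gates polynomial in $n$, $m$ and
$1/\delta$.

\subsection{Creation and annihilation operators}
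Fix the strings $P_1,\dots,P_m$ and let $\E_g$ denote the expectation over
$g=(g_1,\dots,g_m)$. Let $\Ka$ be the Hilbert space of $\Aa$--valued functions
of $g$, with $\langle\Phi,\Psi\rangle=\E_g\tr\Phi^*\Psi$. Strings act on $\Ka$
by left multiplication, and $S$ acts pointwise. Put
\[
\partial_j=\frac{\partial}{\partial g_j},\qquad
\partial_j^*=g_j-\partial_j,\qquad
N=\sum_j\partial_j^*\partial_j,\qquad
a=\frac1{\sqrt m}\sum_jP_j\partial_j .
\]
Then $\partial_j\partial_l^*=\delta_{jl}+\partial_l^*\partial_j$ and $X=a+a^*$.
The operator $N$ multiplies a Hermite polynomial by its total degree, and it
commutes with $S$. The subspace $\Ka_\ell$ on which $N\le\ell$ consists of the
polynomials of degree at most $\ell$.

\section{The Main Theorem}\label{sec:main}

\begin{theorem}\label{th:main}
There are absolute constants $C$ and $\eta_0>0$ with the following property.
Consider the dense or the sparse model, of spins or of fermions, and suppose
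that the number $\eta$ in (\ref{eq:eta}) is at most $\eta_0$. Then
\begin{equation}\label{eq:main}
(1-C\eta)\,E_*\ \le\ \E\,\En\ \le\ \E\,\lmax(X)\ \le\ (1+C\eta)\,E_* .
\end{equation}
\end{theorem}

\begin{remark}
The variable $\lmax(X)-\En$ is nonnegative. By Markov's inequality it is at
most $\sqrt\eta\,E_*$ with probability at least $1-2C\sqrt\eta$. In the sparse
model $m=nk^8$ terms already give $\eta=2/k+k/\sqrt n$.
\end{remark}

\begin{remark}
The output is far from a product state: for spins, product states reach only
energy $e^{-\Omega(k)}\sqrt n$, see \cite[Sect.~3]{BCD}.
\end{remark}

The first inequality in (\ref{eq:main}) needs only two properties of the list
of strings.

\begin{proposition}\label{prop:energy}
Let $P_1,\dots,P_m\in\Pa_k$ be fixed, and let
$\frac1k+\frac k{\sqrt n}\le\eta\le\eta_0$. Suppose that for every string $B$,
with $x=\kappa k|B|/n$, we have:
\begin{enumerate}
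\item\label{as:1} (exchange signs)
\[
\frac1m\sum_j\eps(P_j,B)\ge\Big(1-\frac xk\Big)_+^k-5\eta^2,
\]
\item\label{as:2} (overlaps are small)
\[
\frac1m\sum_j\Big(\frac{o(P_j,B)}{k}\Big)^4\le5\eta^4(1+x)^4.
\]
\end{enumerate}
Then $\E_g\,\En\ge(1-C\eta)E_*$.
\end{proposition}

\begin{proposition}\label{prop:examples}
Let $\eta<1$ be given by (\ref{eq:eta}). Assumptions (\ref{as:1}) and
(\ref{as:2}) hold in the dense models. In the sparse models they hold with
probability at least $1-e^{-n}$.
\end{proposition}

This proposition and the next three lemmas are proved in Sect.~\ref{sec:tech}.
For $t\ge0$ let
\[
\Phi_t=e^{itX}\in\Ka,\qquad \nu(t)=\langle\Phi_t,N\Phi_t\rangle .
\]

\begin{lemma}\label{lem:phi}
The unit vector $\Phi_t$ has the following properties.
\begin{enumerate}
\item[(a)] It belongs to the joint spectral subspace of $S$ and $N$ on which
$S\le kN$.
\item[(b)] For every $p\ge1$ we have
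$\langle\Phi_t,N(N-1)\cdots(N-p+1)\Phi_t\rangle\le t^{2p}$.
\item[(c)] If a linear map $R:\Aa\to\Aa$ multiplies each string by a real
number, then $\langle\partial_j\Phi_t,P_jR\Phi_t\rangle$ is purely imaginary.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:nu}
We have $\nu(0)=\nu'(0)=0$ and
\[
\nu''(t)=\frac2m\sum_j\langle\Phi_t,P_j\Phi_tP_j\rangle,\qquad
\langle a\Phi_t,\Phi_t\rangle=-\frac i2\,\nu'(t).
\]
\end{lemma}

\begin{lemma}\label{lem:ode}
Let $\zeta\ge0$ and $\alpha>0$ satisfy $\alpha^2=1-\frac1k-\zeta(1+\tau^2)$.
Suppose that $y\in C^2[0,\tau]$, $y(0)=y'(0)=0$, $0\le y\le\tau^2$ and
\[
y''\ge2\Big(1-\frac yk\Big)_+^k-2\zeta .
\]
Then $y'(\tau)\ge2\alpha\tanh(\alpha\tau)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We first show that $\nu'(T)\ge(1-C\eta)E_*$. The map
$A\mapsto\frac1m\sum_jP_jAP_j$ multiplies a string $B$ by
$\frac1m\sum_j\eps(P_j,B)$. The function $f(x)=(1-x/k)_+^k$ is nonincreasing
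and convex. Using in turn Lemma~\ref{lem:nu} with assumption (\ref{as:1}),
Lemma~\ref{lem:phi}(a), and Jensen's inequality, we get
\[
\frac{\nu''(t)}2+5\eta^2
\ge\Big\langle\Phi_t,f\Big(\frac{\kappa kS}{n}\Big)\Phi_t\Big\rangle
\ge\langle\Phi_t,f(\lambda N)\Phi_t\rangle
\ge f\big(\lambda\nu(t)\big).
\]
Also $\nu(t)\le t^2$ by Lemma~\ref{lem:phi}(b). Hence
$y(u)=\lambda\nu(u/\sqrt\lambda)$ satisfies the assumptions of
Lemma~\ref{lem:ode} with $\zeta=5\eta^2$. If $\eta_0$ is small, then
$\alpha\ge1-C\eta\ge\frac12$ and
$\tanh(\alpha\tau)\ge1-2e^{-\tau}=1-2\eta$. Therefore
\begin{equation}\label{eq:speed}
\nu'(T)=\frac{y'(\tau)}{\sqrt\lambda}\ge(1-C\eta)E_* .
\end{equation}

Next we compare $\E_g\En$ with $\nu'(T)$. Write $\Phi=\Phi_T$. Let $\Theta_j$
multiply each string $B$ by $\theta(k+|B|-|P_jB|)$. Since $e^{i\theta k}=i$, we
have
\[
e^{i\theta S}P_je^{-i\theta S}=iP_je^{-i\Theta_j}
\]
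as operators on $\Aa$. Gaussian integration by parts gives
\begin{equation}\label{eq:parts}
\E_g\En=\frac2{\sqrt m}\sum_j\Re\langle\partial_jV,P_jV\rangle
=\frac2{\sqrt m}\sum_j\Re\langle\partial_j\Phi,iP_je^{-i\Theta_j}\Phi\rangle .
\end{equation}
We decompose $ie^{-i\Theta_j}=i+\sin\Theta_j-i(1-\cos\Theta_j)$. The first
summand contributes $2\Re\big(i\langle a\Phi,\Phi\rangle\big)=\nu'(T)$ by
Lemma~\ref{lem:nu}. The second contributes nothing, by Lemma~\ref{lem:phi}(c).
As $\sum_j\|\partial_j\Phi\|^2=\nu(T)\le T^2$, the Cauchy--Schwarz inequality
yields
\[
|\E_g\En-\nu'(T)|\le
2T\Big(\frac1m\sum_j\|(1-\cos\Theta_j)\Phi\|^2\Big)^{1/2}.
\]

By (\ref{eq:weight}) the eigenvalue of $1-\cos\Theta_j$ on $B$ is at most
$\frac{\pi^2}{2}(o(P_j,B)/k)^2$. Assumption (\ref{as:2}) and
Lemma~\ref{lem:phi}(a) now give
\[
\frac1m\sum_j\|(1-\cos\Theta_j)\Phi\|^2
\le C\eta^4\langle\Phi,(1+\lambda N)^4\Phi\rangle\le C\eta^4\tau^8 .
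\]
In the last step we used Lemma~\ref{lem:phi}(b) together with
$\lambda T^2=\tau^2\ge1\ge\lambda$. Since $2T=\tau E_*$, we conclude that
\[
|\E_g\En-\nu'(T)|\le C\eta^2\tau^5E_*\le C\eta E_*,
\]
and the claim follows from (\ref{eq:speed}).
\end{proof}

\begin{proof}[Proof of the first inequality in Theorem \ref{th:main}]
For the dense models we combine Propositions \ref{prop:energy} and
\ref{prop:examples}. For the sparse models we condition on the strings. For any
choice of strings, (\ref{eq:parts}) and the Cauchy--Schwarz inequality give
$|\E_g\En|\le2T=\tau E_*$. The exceptional choices therefore cost at most
$e^{-n}(1+\tau)E_*$. This is at most $C\eta E_*$ because $\eta\ge n^{-1/2}$.
\end{proof}

\section{The Largest Eigenvalue}\label{sec:norm}

\begin{theorem}\label{th:norm}
Consider the dense spin model with $n\ge16$ and $1\le k\le n/8$. Let
$s_0=\min(k,\lfloor\sqrt n/4\rfloor)$. Then
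\[
\E\|X\|\le\frac{\sqrt{3n}}{s_0}
\left(1+C\Big(\frac1{s_0}+\frac{s_0^2}{n}+\frac kn\Big)\right).
\]
In particular $\E\|X\|\le C\max(1,\sqrt n/k)$.
\end{theorem}

The lower bound $\E\|X\|=\Omega(\sqrt n/k)$ for $1<k<n$ is contained in
\cite[Theorem~3.1]{BCD}, so this proves the conjecture made there.

The difficulty is that $a$ does not satisfy a closed relation like
(\ref{eq:q}). When we exchange $a$ and $a^*$, each shared site produces a new
operator, in which the Pauli matrix at that site is prescribed. We shall
estimate all such operators at once.

For strings $u,P$ we write $u\subseteq P$ if $P$ agrees with $u$ on the support
of $u$. The derivative $\partial_j$ is now denoted by $\partial_{P_j}$. For
$r+s=k$ and $u\in\Pa_r$ we define
\[
c_u=\gamma_r\sum_{Q\in\Pa_s}Q\,\partial_{uQ},\qquad
\gamma_r^{-2}=\binom kr3^s\binom{n-r}{s},
\]
with the convention that $\partial_{uQ}=0$ if the supports of $u$ and $Q$ meet.
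For $r=0$ the only such operator is $a$. Fix $\ell\ge1$ and put
\[
z_s=\sup\Big\{\sum_{u\in\Pa_{k-s}}\|c_u\xi\|^2:\
\xi\in\Ka_\ell,\ \|\xi\|=1\Big\},\qquad 0\le s\le k.
\]
Thus $z_k$ is the squared norm of $a$ on $\Ka_\ell$. We also put
\[
\lambda_s=\frac{4s^2}{3n},\qquad \mu_s=\frac{4s^2}{3(n-k)}.
\]

The factorisation of the exchange sign over sites enters through the following
lemma, proved in Sect.~\ref{sec:tech}. For $0\le h\le s$ define
$I_h:\ell^2(\Pa_s)\to\ell^2(\Pa_h)$ by $(I_hf)(w)=\sum_{Q\supseteq w}f(Q)$.

\begin{lemma}\label{lem:sign}
Let $1\le s\le\sqrt n/4$, and regard $\eps=(\eps(Q,Q'))$ as an operator on
$\ell^2(\Pa_s)$. There is a number $0\le\rho_s\le1-2\lambda_s$ such that
\[
-\Lambda\le\eps\le\Lambda,\qquad\text{where}\quad
\Lambda=\rho_sI_0^*I_0+\sum_{h=1}^s4^hI_h^*I_h .
\]
\end{lemma}

\begin{proposition}\label{prop:rec}
We have $z_k\le z_s\le\ell$ for $0\le s\le k$. For $1\le s\le s_0$ we have
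\begin{equation}\label{eq:rec}
2\lambda_sz_s\le1+\sum_{h=1}^s\frac{\mu_s^h}{h!}\,z_{s-h}.
\end{equation}
\end{proposition}

\begin{proof}
Let $r=k-s$. Each $u\in\Pa_r$ is contained in $3^s\binom{n-r}s$ elements of
$\Pa_k$, and each element of $\Pa_k$ contains $\binom kr$ elements of $\Pa_r$.
The Cauchy--Schwarz inequality thus gives
$\sum_u\|c_u\xi\|^2\le\sum_P\|\partial_P\xi\|^2$, whence $z_s\le\ell$.
Furthermore
\[
a=\frac{\gamma_0}{\gamma_r\binom kr}\sum_{u\in\Pa_r}u\,c_u
=\frac1{\sqrt{|\Pa_r|}}\sum_{u\in\Pa_r}u\,c_u ,
\]
so $\|a\xi\|^2\le\sum_u\|c_u\xi\|^2$ and $z_k\le z_s$.

The number $z_s$ is the squared norm of the map $\xi\mapsto(c_u\xi)_u$ from
$\Ka_\ell$ to $\bigoplus_u\Ka_{\ell-1}$. Passing to the adjoint, we find
$\xi_u\in\Ka_{\ell-1}$ with $\sum_u\|\xi_u\|^2=1$ and
\[
z_s=\Big\|\sum_uc_u^*\xi_u\Big\|^2
=\sum_{u,v\in\Pa_r}\langle\xi_u,c_uc_v^*\xi_v\rangle .
\]
If $P\in\Pa_k$ is written as $P=uQ=vQ'$ with $Q,Q'\in\Pa_s$, then
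$QQ'=(uP)(Pv)=uv$. The commutation relations for the derivatives therefore give
\[
c_uc_v^*=G_{uv}\,uv+\gamma_r^2\sum_{Q,Q'}\eps(Q,Q')\,
(Q'\partial_{vQ'})^*(Q\partial_{uQ}),
\]
where $G_{uv}=\gamma_r^2\,|\{P\in\Pa_k:u\subseteq P,\ v\subseteq P\}|$. The
matrix $G$ is symmetric, with nonnegative entries and row sums equal to one.
Hence $\sum_{u,v}G_{uv}\langle u\xi_u,v\xi_v\rangle\le1$.

Define $x_{uv}\in\ell^2(\Pa_s)\otimes\Ka$ by
$x_{uv}(Q)=\gamma_rQ\,\partial_{uQ}\xi_v$. The inequalities
$-\Lambda\le\eps\le\Lambda$, applied to $x+x'$ and $x-x'$, imply
$2\Re\langle x,\eps x'\rangle\le
\langle x,\Lambda x\rangle+\langle x',\Lambda x'\rangle$. It follows that
\begin{equation}\label{eq:flip}
z_s\le1+\Re\sum_{u,v}\langle x_{vu},\eps\,x_{uv}\rangle
\le1+\sum_{u,v}\langle x_{uv},\Lambda x_{uv}\rangle .
\end{equation}

Let $w\in\Pa_h$. If the supports of $u$ and $w$ meet, then $(I_hx_{uv})(w)=0$.
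Otherwise
\[
(I_hx_{uv})(w)=\frac{\gamma_r}{\gamma_{r+h}}\,w\,c_{uw}\xi_v .
\]
Each element of $\Pa_{r+h}$ is of the form $uw$ in $\binom{r+h}h$ ways, so
\begin{align*}
4^h\sum_{u,v}\|I_hx_{uv}\|^2
&\le4^h\binom{r+h}h\frac{\gamma_r^2}{\gamma_{r+h}^2}\,z_{s-h}\\
&=\Big(\frac43\Big)^h\frac{\binom sh^2}{\binom{n-r}h}\,z_{s-h}
\le\frac{\mu_s^h}{h!}\,z_{s-h}.
\end{align*}
Here we used $\binom sh/\binom{n-r}h\le(s/(n-r))^h$. The estimate holds also
for $h=0$. Inserting it into (\ref{eq:flip}) and using
$1-\rho_s\ge2\lambda_s$, we obtain (\ref{eq:rec}).
\end{proof}

Roughly, (\ref{eq:rec}) says that
$z_s\le\frac12\lambda_s^{-1}+\frac12z_{s-1}$. The trivial bound $\ell$ is
therefore forgotten exponentially fast as $s$ grows.

\begin{proof}[Proof of Theorem \ref{th:norm}]
Take $\ell=ns_0$ and $\delta=1/s_0+s_0^2/n+k/n$. Put
\[
d_j=\lambda_{s_0}z_{s_0-j}-1,\qquad
d=\max_{0\le j\le s_0}\Big(\frac34\Big)^j(d_j)_+ .
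\]
We claim that $d\le C\delta$. For $j>s_0/2$ the bound $z_s\le\ell$ gives
\[
\Big(\frac34\Big)^jd_j\le\frac43\,s_0^3\Big(\frac34\Big)^{s_0/2}
\le\frac C{s_0}.
\]

Let now $j\le s_0/2$, $s=s_0-j$ and $p_h=\mu_s^h/(2\lambda_sh!)$. We have
$\mu_s/\lambda_s=n/(n-k)\le\frac87$ and $\mu_s\le\frac2{21}$. Therefore
\[
\sum_{h\ge1}p_h=\frac{e^{\mu_s}-1}{2\lambda_s}\le\frac12+C\delta,\qquad
\sum_{h\ge1}\Big(\frac43\Big)^hp_h=\frac{e^{4\mu_s/3}-1}{2\lambda_s}\le\frac56 .
\]
Moreover $\lambda_{s_0}/\lambda_s=(1-j/s_0)^{-2}\le1+6j/s_0$. From
(\ref{eq:rec}) we get
\[
d_j\le\frac{\lambda_{s_0}}{2\lambda_s}-1+\sum_{h=1}^sp_h(1+d_{j+h})
\le\frac{3j}{s_0}+C\delta+\frac56\Big(\frac43\Big)^jd .
\]
The two cases together give $d\le C\delta+\frac56d$, which proves the claim. In
particular
\[
z_k\le z_{s_0}\le\frac{1+C\delta}{\lambda_{s_0}}.
\]

For $j<\ell$ the operator $X=a+a^*$ maps $\Ka_j$ to $\Ka_{j+1}$ with norm at
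most $2\sqrt{z_k}$. Applying it $\ell$ times to the constant function $1$, we
find that $\E\tr X^{2\ell}\le(2\sqrt{z_k})^{2\ell}$. Hence
\[
\E\|X\|\le\big(2^n\,\E\tr X^{2\ell}\big)^{1/(2\ell)}
\le2^{1/(2s_0)}\cdot2\sqrt{z_k}\le(1+C\delta)\frac{\sqrt{3n}}{s_0}.
\qedhere
\]
\end{proof}

The passage to sparse models is a universality statement of the kind proved by
Anschuetz, Gamarnik and Kiani \cite{AGK}. A short proof of the version we need
is included in Sect.~\ref{sec:tech}.

\begin{lemma}\label{lem:sparse}
Let $X$ be a dense model and $X'$ the corresponding sparse model with $m$
terms. Then $|\E\lmax(X')-\E\lmax(X)|\le Cn^{3/4}m^{-1/4}$.
\end{lemma}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
Only the last inequality in (\ref{eq:main}) remains. We may assume that
$\eta_0\le\frac14$, so that $4\le k<\sqrt n/4$. For dense spins we apply
Theorem~\ref{th:norm} with $s_0=k$. For dense fermions we use
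\cite[Theorem~1.1]{BKM}, which states that $\E\|X\|\le\sqrt{2n}/k+O(1)$ for
even $n\ge k\ge2$ with $k^2/n<1/16$. This is at most $(1+Ck/\sqrt n)E_*$.
For the sparse models we add the error of Lemma~\ref{lem:sparse}, which is at
most $Ck(n/m)^{1/4}E_*$.
\end{proof}

\section{Proofs of Technical Lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{lem:phi}]
The norm $\|X\|$ is at most the Euclidean norm of $g$. Hence the series
$\Phi_t=\sum_p(it)^pX^p/p!$ and its partial derivatives converge in $\Ka$.

(a) Consider a term $g_{j_1}\cdots g_{j_p}P_{j_1}\cdots P_{j_p}$, and let $J$
be the set of indices which occur in it an odd number of times. The matrix
factor is a multiple of a string of weight at most $k|J|$. The scalar factor is
odd in each $g_j$ with $j\in J$, so its Hermite expansion contains only degrees
at least $|J|$. Thus every term lies in the required subspace.

(b) The left-hand side equals
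$\sum_{j_1,\dots,j_p}\|\partial_{j_1}\cdots\partial_{j_p}\Phi_t\|^2$. By
Duhamel's formula each of these $m^p$ derivatives has operator norm at most
$(t/\sqrt m)^p$.

(c) Expand $\langle\partial_jX^p,P_jRX^{p'}\rangle$ into words. Each word in
the $P_l$ is an eigenvector of $R$ with a real eigenvalue. A term is therefore
a real multiple of
\[
\tr\big(P_{j_p}\cdots P_{j_1}\,P_j\,P_{l_1}\cdots P_{l_{p'}}\big).
\]
Its Gaussian factor vanishes unless every index occurs an even number of times
in this product. In that case $p+p'$ is odd, and the product is $\pm1$, because
the strings square to one and commute up to sign. The coefficient
$\overline{(it)^p}(it)^{p'}$ is then purely imaginary.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nu}]
Let $P_j(u)=e^{iuX}P_je^{-iuX}$ and $\chi(u)=\frac1m\sum_j\E_g\tr P_jP_j(u)$.
This function is real and even, and
$\chi(u)=\frac1m\sum_j\langle\Phi_u,P_j\Phi_uP_j\rangle$. Duhamel's formula
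reads
\[
\partial_j\Phi_t=\frac i{\sqrt m}\Big(\int_0^tP_j(u)\,du\Big)\Phi_t .
\]
Since $\Phi_t$ takes unitary values, it follows that
\[
\nu(t)=\int_0^t\!\!\int_0^t\chi(u-u')\,du\,du',\qquad
\langle\Phi_t,a\Phi_t\rangle=i\int_0^t\chi(u)\,du .
\]
The first formula gives $\nu'(t)=2\int_0^t\chi(u)\,du$, and all the statements
follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
We have $y''(0)\ge2-2\zeta>0$, so $y'>0$ on some interval $(0,u_0)$. On any
such interval we multiply the differential inequality by $2y'$ and integrate.
This gives
\[
\frac{(y')^2}4\ge
\frac k{k+1}\Big(1-\Big(1-\frac yk\Big)_+^{k+1}\Big)-\zeta y
\ge\alpha^2(1-e^{-y}),
\]
where we used $(1-y/k)_+^{k+1}\le e^{-y}$ and
$y\le(1+y)(1-e^{-y})\le(1+\tau^2)(1-e^{-y})$. In particular $y'(u_0)>0$. Hence
$y'$ has no zero in $(0,\tau]$, and the estimate holds on the whole interval.
It says that the derivative of $\operatorname{arcosh}e^{y/2}$ is at least
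$\alpha$. Therefore $e^{y(\tau)/2}\ge\cosh(\alpha\tau)$ and
\[
y'(\tau)\ge2\alpha\sqrt{1-e^{-y(\tau)}}\ge2\alpha\tanh(\alpha\tau).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
Let $P$ be uniform on $\Pa_k$, and write $b=|B|$ and $o=o(P,B)$. Choose $k$
sites independently and uniformly. They are distinct except with probability at
most $k^2/(2n)$, and given that they are distinct they form a uniform subset.
Since $|1-\kappa|\le1$, formula (\ref{eq:overlap}) gives
\[
\Big|\E\,\eps(P,B)-\Big(1-\frac{\kappa b}n\Big)^k\Big|
\le\frac{k^2}n\le\eta^2 .
\]
For fermions $k$ is even, and for spins $1-\kappa b/n\ge-\frac13$. In both
cases $(1-\kappa b/n)^k\ge(1-x/k)_+^k-3^{-k}$, and $3^{-k}\le k^{-2}\le\eta^2$.

The $p$-th factorial moment of $o$ is at most $(kb/n)^p\le x^p$. Hence
\[
\E\,o^4\le x+7x^2+6x^3+x^4\le2(1+x)^4 .
\]
As $1/k\le\eta$, the dense models satisfy both assumptions with $2$ in place
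of $5$.

In the sparse models the left-hand sides are averages of $m$ independent
variables with values in $[-1,1]$. By Hoeffding's inequality each of them
deviates from its mean by more than $3\sqrt{n/m}$, in a given direction, with
probability at most $e^{-9n/2}$. There are at most $4^n$ strings, and
$2\cdot4^ne^{-9n/2}\le e^{-n}$. Finally $(n/m)^{1/4}\le\eta/k\le\eta^2$, so
$3\sqrt{n/m}\le3\eta^4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sign}]
Let $D$ be the $3\times3$ matrix, indexed by the Pauli matrices, with $0$ on
the diagonal and $-2$ elsewhere. Its norm is $4$, and the constant vector has
eigenvalue $-4$. We have
\[
\eps(Q,Q')=\prod_i\big(1+D(Q_i,Q'_i)\big),
\]
where $i$ runs over the sites common to both supports. Expanding the product,
we get
\[
\eps=\sum_{h=0}^sI_h^*D_hI_h .
\]
Here $D_h$ acts on $\ell^2(\Pa_h)$ as a block diagonal matrix, with one block
$D^{\otimes h}$ for each support. In particular $\|D_h\|=4^h$.

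Both $I_h$ and $I_h^*$ map constants to constants. The constant vector is an
eigenvector of $4^hI_h^*I_h$ with eigenvalue
\[
4^h\binom sh3^{s-h}\binom{n-h}{s-h}=|\Pa_s|\,\omega_h,\qquad
\omega_h=\Big(\frac43\Big)^h\frac{\binom sh^2}{\binom nh}.
\]
Apart from the factor $(4/3)^h$, these numbers are the binomial moments of the
overlap of two random supports. They satisfy $\omega_0=1$,
$\omega_1=\lambda_s$ and the Poisson bound $\omega_h\le\lambda_s^h/h!$. Put
\[
\rho_s=1-2\sum_{h\ \mathrm{odd}}\omega_h .
\]
Then $1-2\sinh\lambda_s\le\rho_s\le1-2\lambda_s$, and $\rho_s\ge0$ because
$\lambda_s\le\frac1{12}$.

The selfadjoint operators $\eps$ and $\Lambda\ge0$ both have the constant
vector as an eigenvector, with the same eigenvalue
$|\Pa_s|\sum_h(-1)^h\omega_h$. It remains to compare them on vectors $f$
orthogonal to the constants. For these $I_0f=0$, and
\[
|\langle f,\eps f\rangle|\le\sum_{h\ge1}4^h\|I_hf\|^2
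=\langle f,\Lambda f\rangle .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
For $b>0$ and hermitian $H\in\Aa$ let $F(H)=b^{-1}\log\Tr e^{bH}$. Then
$0\le F(H)-\lmax(H)\le n/b$. By Duhamel's formula and H\"older's inequality,
any derivative of order $p$ of $\Tr e^{bH}$ in the directions of strings has
modulus at most $b^p\Tr e^{bH}$. Hence all such derivatives of $F$ of order
four are bounded by $Cb^3$. Write $F_{PP}$ for the second derivative in the
direction $P$.

Take $X$ and $X'$ independent and put $H_u=\sqrt u\,X'+\sqrt{1-u}\,X$. Let
$g_j$ and $P_j$ be the coefficients and the strings of $X'$. Let $P$ be uniform
on $\Pa_k$ and independent of everything else. Gaussian integration by parts
gives, for $0<u<1$,
\[
\frac d{du}\E F(H_u)
=\frac1{2m}\sum_{j=1}^m\big(\E F_{P_jP_j}(H_u)-\E F_{PP}(H_u)\big).
\]
In the $j$-th summand replace $H_u$ by $H_u-\sqrt{u/m}\,g_jP_j$. By Taylor's
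formula in the centred variable $g_j$, this changes each expectation by at most
$Cb^3/m$. The new matrix is independent of $P_j$ and $P$, so the two
expectations become equal. Thus $|\E F(X')-\E F(X)|\le Cb^3/m$, and it remains
to choose $b=(nm)^{1/4}$.
\end{proof}

\end{document}
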